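\documentclass[11pt,reqno]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sign}{sign}
\def\Rr{\mathbb{R}}
\def\Cc{\mathbb{C}}
\def\cC{\mathcal{C}}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\cT{\mathcal{T}}
\def\mm{\mathfrak{m}}
\def\p{\partial}
\def\ka{\kappa}
\def\wt{\widetilde}
\def\mez{\tfrac12}

\title{Proof of existence of large-amplitude steady waves behind a submerged body in deep water}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

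\begin{abstract}
We prove that a stream of infinite depth and of any speed, flowing past a smooth submerged body of any shape, admits a global continuum of exact steady flows that are flat upstream. Whenever the drag is nonzero, these flows carry waves that persist all the way downstream. Flows with such a wake had previously been constructed only by perturbation. The continuum starts with the body infinitely deep. It goes on until the surface stagnates, meets the body or becomes vertical, or until the drag is that of an almost extreme wave.
\end{abstract}

\maketitle

\section{Introduction}

We study the two-dimensional irrotational flow of inviscid water of infinite depth past a fixed body that lies beneath the free surface $S$. Far ahead of the body the surface is flat, while behind it stands a train of waves that never dies out. This is a standard way of producing the steady waves of Stokes \cite{Stokes}, and the force needed to maintain them is called the {\it wave resistance}. The problem goes back to Rayleigh \cite{Rayleigh} and Kelvin \cite{Kelvin}, and Lamb \cite{Lamb} treated its linearization for a submerged cylinder in 1913. For the exact equations, no existence theorem seems to be known once the waves cease to be small. Such a theorem is the subject of this paper.

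Let the stream flow from left to right with speed $c>0$ at great depths, let $g>0$ be the gravitational acceleration, and let the density be $1$. Fix a compact set $B\subset\Rr^2$ that is bounded by a smooth Jordan curve and has the origin in its interior. The body is the translate $B_d=B-(0,d)$. We regard its depth $d$ as a parameter, with $d=\infty$ meaning that there is no body. A {\it steady flow} is a smooth solution of the exact equations, without circulation around $B_d$, whose surface $S=\{y=\eta(x)\}$ satisfies the {\it radiation condition} $\eta(x)\to0$ as $x\to-\infty$. We write $R$ for the drag on the body.

A bounded steady wave with no body and no radiation condition will be called a {\it free wave}. It too has a resistance. We denote by $R_*$ the lowest resistance with which free waves of speed $c$ can approach stagnation. Precise definitions are in Section \ref{sec:problem}.

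\begin{theo}\label{main}
For every body $B$ and all $c,g>0$, there is a connected set $\cC$ of steady flows that contains the uniform stream $(d,\eta)=(\infty,0)$ and has at least one of the following properties.
\begin{itemize}
\item[(a)] The infimum over $\cC$ of the fluid speed on $S$ is zero.
\item[(b)] The infimum over $\cC$ of $\dist(B_d,S)$ is zero.
\item[(c)] The slope of $S$ is unbounded on $\cC$, and for some flow in $\cC$ the pressure is below atmospheric somewhere on the body.
\item[(d)] Every number in $[0,R_*)$ is the drag of some flow in $\cC$.
\end{itemize}
The set $\cC$ contains a flow for every sufficiently large $d$. Moreover, $R_*\ge c^4/(750g)$.
\end{theo}

For comparison, the computed resistance of the steepest Stokes waves is about $0.02\,c^4/g$; see \cite{Duncan2,MakPet}. Thus each of the four alternatives takes the flow out of the perturbative range. Our second theorem describes the wake of an arbitrary steady flow.

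\begin{theo}\label{wake}
For every steady flow, with $\Phi$ denoting the velocity potential along $S$,
\begin{equation}\label{dragformula}
R=\frac g2\,\lim_{X\to\infty}\frac{\int_0^X\eta^2\,d\Phi}{\int_0^X d\Phi},\qquad 0\le R\le C_0\frac{c^4}{g},
\end{equation}
where $C_0$ is an absolute constant. If $R=0$, then $\eta(x)\to0$ as $x\to+\infty$. If $R>0$, then there is $L>0$ such that every interval of length $L$ far enough downstream contains a point where $g\eta^2\ge R$.
\end{theo}

The linearized problem has a long history, for which we refer to Havelock \cite{Havelock} and to the book \cite{KMV}. Tuck \cite{Tuck} showed that nonlinear effects matter even for a circular cylinder of modest size. Steep wakes were computed by Scullen and Tuck \cite{ScuTuc}, and Duncan \cite{Duncan1} measured them up to and beyond breaking. The rigorous nonlinear results with downstream waves that are known to us are all perturbative and concern finite depth. They include the work of Mielke \cite{Mielke} on localized perturbations, of Nalimov \cite{Nalimov} on flow from beneath a shield, and of Pagani and Pierotti \cite{PagPie} on a slender semisubmerged body.

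Large waves, on the other hand, have been constructed when the profile is periodic or tends to a constant at both ends. We mention Keady and Norbury \cite{KeaNor}, Amick and Toland \cite{AmiTol}, Constantin and Strauss \cite{ConStr}, and Chen, Walsh and Wheeler \cite{CWW}. Forced waves of these kinds are treated by Wheeler \cite{Wheeler}, by Chu, Wang and Zhang \cite{CWZ} and, in porous media, by Nguyen and Stevenson \cite{NguSte}. A wake is of neither kind. It has no symmetry and no monotonicity, and its behavior at $+\infty$ is one of the unknowns.

Our starting point was the proof by Nguyen and Strauss \cite{NguStr} that small Stokes waves in deep water suffer the instability of Benjamin and Feir \cite{BenFei}. That paper was followed by a full description of the spectrum near the origin \cite{BMV} and, in finite depth, by generic instability at all amplitudes \cite{RSY}. In those works the wave train is given, whereas we ask how it is generated. As pointed out in \cite{NguStr}, the center manifold reduction that works in finite depth \cite{BriMie} is unavailable in deep water. The same obstacle affects the method of \cite{Mielke}. As in \cite{NguStr}, we work instead with a Riemann mapping onto the lower half-plane, although here the surface is neither periodic nor small.

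We add a friction term, as Rayleigh did in the linear theory, and solve the damped problem globally by degree theory. Then we remove the friction. The idea of passing to the limit in a sequence of continua is taken from \cite{AmiTol}. The main difficulty is that the limit is only local in $x$, so that the radiation condition could be lost. It is recovered from the {\it flow force}. Friction makes this quantity monotone up to an integrable error, and we prove that it controls the size of every free wave. The harmonic function used in that estimate is the deep-water analogue of the flow force flux function of Kozlov, Lokharu and Wheeler \cite{KLW}. The nonexistence of deep-water solitary waves, due to Craig \cite{Craig}, Hur \cite{Hur} and Ifrim and Tataru \cite{IfrTat}, is a related statement. We cannot use it because our limits are not known to decay.

Several questions remain open. We do not decide which alternative in Theorem \ref{main} occurs for a given body. Alternative (d) is present because the damped flows might approach stagnation at points that escape downstream. We do not prove that the wake converges to a Stokes wave, and we say nothing about uniqueness or stability.

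The paper is arranged as follows. Section \ref{sec:problem} states the equations. In Section \ref{sec:riemann} we reduce them to a single equation on the line, in which the body appears only through a decaying coefficient $b$, and we introduce the friction. Section \ref{sec:force} is about the flow force. Its main result, Proposition \ref{prop:coercive}, bounds a free wave by its resistance. In Section \ref{sec:bounds} we derive the a priori bounds that reduce all possible degeneracies to those listed in Theorem \ref{main}. The damped problem is solved in Section \ref{sec:friction}. In Section \ref{sec:proof} we let the friction vanish and prove both theorems. The facts we need about the Riemann mapping and about $b$ are proved in the two appendices.

\section{The steady flow problem and free waves}\label{sec:problem}

Measuring velocities in units of $c$ and lengths in units of $c^2/g$, we assume from now on that $c=g=1$. The unit of drag is then $c^4/g$. We write $C_b^k$ and $C_b^{k,1/2}$ for the usual spaces of bounded functions on $\Rr$ with uniform norms, and $C_b^\infty=\bigcap_k C_b^k$. Constants may depend on the shape $B$ unless they are called absolute.

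Let $\eta\in C_b^\infty$ and suppose that $\Omega=\{y<\eta(x)\}$ contains $B_d$. The velocity is $(\Psi_y,-\Psi_x)$, where the stream function $\Psi$ is smooth up to the boundary and satisfies
\begin{equation}\label{sys}
\begin{cases}
\Delta\Psi=0\quad\text{in }\Omega\setminus B_d,\\
\Psi=0\ \text{ and }\ |\nabla\Psi|^2+2y=1\quad\text{on }S,\\
\Psi\text{ is constant on }\p B_d\ \text{ and }\ \oint_{\p B_d}\p_n\Psi\,ds=0,\\
\Psi-y\text{ is bounded}.
\end{cases}
\end{equation}
The second line consists of the kinematic condition and Bernoulli's law. The third says that the body is impermeable and carries no circulation, and it is omitted if $d=\infty$. The last line makes the stream uniform at great depths. We shall see that $\Psi$ is determined by $(d,\eta)$. The pressure in excess of atmospheric and the drag are
\begin{equation}\label{pressure}
\Pi=\mez-y-\mez|\nabla\Psi|^2,\qquad R=-\oint_{\p B_d}\Pi\,n_1\,ds,
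\end{equation}
where $n$ points out of the body.

\begin{defi}
A steady flow is a pair $(d,\eta)\in(-\infty,\infty]\times C_b^\infty$ for which \eqref{sys} has a solution and $\eta(x)\to0$ as $x\to-\infty$. Steady flows converge if their depths converge and their profiles converge, with all derivatives, on bounded intervals. A free wave is any $\eta\in C_b^\infty$ for which \eqref{sys} has a solution with $d=\infty$.
\end{defi}

The {\it resistance of a free wave} is
\begin{equation}\label{Rfree}
R=\mez\eta(x)^2+\mez\int_{-\infty}^{\eta(x)}\big(\Psi_x^2-(\Psi_y-1)^2\big)\,dy .
\end{equation}
We verify in Section \ref{sec:force} that it does not depend on $x$. Finally we set
\begin{equation}\label{Rstar}
R_*=\lim_{\delta\downarrow0}\ \inf\big\{R:\ \eta\text{ is a free wave with }\inf(1-2\eta)\le\delta\big\}.
\end{equation}
The infimum increases as $\delta$ decreases, so the limit exists.

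\section{Riemann mapping and the effect of the body}\label{sec:riemann}

\subsection{Conformal variables}
Write $\zeta=\xi+i\sigma$ and $\Cc_-=\{\sigma<0\}$. The Poisson integral is
\[
P_hf(\xi)=\frac1\pi\int_\Rr\frac{h\,f(t)}{(\xi-t)^2+h^2}\,dt .
\]
For a real function $w\in C_b^{1,1/2}$ we define on $\Cc_-$
\begin{equation}\label{defz}
z(\zeta)=\zeta+W(\zeta),\qquad W(\zeta)=\frac1\pi\int_\Rr w(t)\Big(\frac1{\zeta-t}+\frac t{1+t^2}\Big)dt .
\end{equation}
Then $\IM W(\xi-ih)=P_hw(\xi)$ and $\RE z(-i)=0$. Differentiating \eqref{defz} gives
\begin{equation}\label{Wbound}
|W'(\xi-ih)|\le h^{-1}P_h|w|(\xi).
\end{equation}
The function $W'$ is bounded and continuous on $\overline{\Cc_-}$, and $W'=|D|w+iw'$ on $\Rr$. Translating $w$ translates $W'$.

We call $w$ {\it admissible} if $\inf_\Rr\RE z'>0$. In that case $\RE z'$ has the same lower bound in $\Cc_-$, and we write
\[
\log z'=\tau+i\theta,\qquad|\theta|<\pi/2 .
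\]
On $\Rr$ the function $\theta$ is the inclination of the surface.

\begin{prop}\label{prop:riemann}
If $w$ is admissible, then $z$ is a bi-Lipschitz map of $\overline{\Cc_-}$ onto $\{y\le\eta(x)\}$, where $\eta(\RE z(\xi))=w(\xi)$. The map $w\mapsto\eta$ is a bijection from the admissible elements of $C_b^\infty$ onto $C_b^\infty$.
\end{prop}

The proof is in Appendix \ref{app:riemann}. We use the same names, free wave and steady flow, for $w$ as for $\eta$.

We say that $w_n\to w$ {\it locally} if the sequence is bounded in every $C_b^k$ and converges, with all derivatives, on bounded intervals. The kernel in \eqref{defz} is $O(t^{-2})$. Hence local convergence implies that $z_n\to z$, with all derivatives, on bounded subsets of $\overline{\Cc_-}$.

The distance of a configuration from degeneracy is measured by its {\it margin}. For admissible $w$ put
\begin{equation}\label{margin}
\begin{aligned}
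\mm_\xi(w)&=\min\Big\{\RE z'(\xi),\ \frac1{|z'(\xi)|},\ 1-2w(\xi),\ \frac1{1+|w(\xi)|}\Big\},\\
\mm(d,w)&=\min\Big\{\inf_\xi\mm_\xi(w),\ \dist(B_d,\Rr^2\setminus\Omega)\Big\}.
\end{aligned}
\end{equation}
The distance is $\infty$ if $d=\infty$. We always have $\mm\le1=\mm(\infty,0)$. If $\mm>0$, then $(0,-d)\in\Omega$ and $\eta<\mez$, so that $d>-\mez$.

\subsection{The body}
Let $w$ be admissible with $B_d\subset\Omega$, and put $K=z^{-1}(B_d)$. The function $\psi=\Psi\circ z$ has to satisfy
\begin{equation}\label{psi}
\begin{cases}
\Delta\psi=0\text{ in }\Cc_-\setminus K,\qquad\psi=0\text{ on }\Rr,\qquad\psi-\sigma\text{ is bounded},\\
\psi\text{ is constant on }\p K,\qquad\oint_{\p K}\p_n\psi\,ds=0 .
\end{cases}
\end{equation}
By the last condition, $\psi=\IM f$ for a single-valued holomorphic function $f$, the complex potential. We define $b$ on $\Rr$ by
\[
1+b=\psi_\sigma=f'.
\]
If $d=\infty$, then $\psi=\sigma$ and $b=0$, and we take $\Lambda=1$ in the next lemma.

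\begin{lemm}\label{lemm:body}
Problem \eqref{psi} has a unique solution, and the following hold.
\begin{itemize}
\item[(i)] Let $\Lambda=\max_K|\sigma|/\min_K|\sigma|$. Then $\Lambda^{-1}|\sigma|\le-\psi\le\Lambda|\sigma|$, so that $\Lambda^{-1}\le1+b\le\Lambda$. If $\dist(B_d,S)\ge\delta$, then $\Lambda\le C(\delta)$.
\item[(ii)] If $\mm(d,w)\ge\delta$, then $|b^{(k)}(\xi)|\le C(k,\delta)(1+\xi^2+d^2)^{-1}$ for all $k\ge0$.
\item[(iii)] Suppose that $(d_n,w_n)$ and $(d,w)$ have margins at least $\delta$, that $d_n\to d$, and that $w_n\to w$ uniformly on bounded intervals. Then $b_n\to b$ locally.
\end{itemize}
\end{lemm}

The proof is in Appendix \ref{app:body}.

\subsection{The equation with friction}
On $S$ we have $|\nabla\Psi|=(1+b)/|z'|$. So \eqref{sys} reduces to $(1+b)^2=|z'|^2(1-2w)$. We embed this equation in the family
\begin{equation}\tag{$E_\ka$}
(1+b)^2=|z'|^2\,Q\quad\text{on }\Rr,\qquad Q=1-2w-2\ka p,\qquad p=(1-\p_\xi^2)^{-1}w',
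\end{equation}
where $\ka\ge0$. Solutions are always understood to be admissible, with $B_d\subset\Omega$.

The term $\ka p$ is an artificial surface pressure. It is dissipative, and it is of lower order than $w$. Indeed, $p$ is the convolution of $w$ with $-\mez\sign(\xi)e^{-|\xi|}$, so that $|p|\le\sup|w|$. It follows that
\begin{equation}\label{Qlower}
Q\ge\delta/2\qquad\text{if }\ \mm(d,w)\ge\delta\ \text{ and }\ \ka\le\delta^2/4 .
\end{equation}
Every solution of $(E_0)$ has positive margin, by Lemma \ref{lemm:body}(i).

\section{The flow force}\label{sec:force}

\subsection{Basic identities}
For admissible $w$ we define
\begin{equation}\label{defr}
\cF(\xi+i\sigma)=i\int_{-\infty}^\sigma\frac{W'^2}{z'}(\xi+it)\,dt,\qquad r(\xi)=\mez w(\xi)^2-\mez\IM\cF(\xi).
\end{equation}
By \eqref{Wbound}, $\cF$ is holomorphic, $\cF'=W'^2/z'$, and $|\cF|\le C/(1+|\sigma|)$. Translating $w$ translates $r$. If $w_n\to w$ locally and $\RE z_n'$ is uniformly bounded below by a positive number, then $r_n\to r$ on bounded intervals by dominated convergence.

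Since $W'^2/z'=z'-2+1/z'$ and $\IM z'=w'$ on $\Rr$, we have
\begin{equation}\label{rprime}
r'=w'\Big(w-\frac12+\frac1{2|z'|^2}\Big).
\end{equation}
Hence $r$ is constant for a free wave. This constant is the resistance \eqref{Rfree}. To see it, note that $U=\Psi_y+i\Psi_x$ equals $1/z'$, so that $(W'^2/z')\,d\zeta=(U-1)^2\,dz$. The image of a vertical ray departs from a vertical ray by only $O(\log|y|)$, while $(U-1)^2=O(y^{-2})$. So Cauchy's theorem turns \eqref{defr} into \eqref{Rfree}.

\begin{lemm}\label{lemm:flux}
Put $\beta=\mez\big(1-(1+b)^{-2}\big)$. Every solution of $(E_\ka)$ satisfies
\begin{equation}\label{flux}
(r-\ka pp')'=-\ka(p^2+p'^2)-\beta Qw' .
\end{equation}
If $\mm(d,w)\ge\delta$ and $\ka\le1$, then $|\beta Qw'|\le C(\delta)/(1+\xi^2)$.
\end{lemm}

\begin{proof}
Substituting $|z'|^{-2}=(1-2\beta)Q$ into \eqref{rprime} gives $r'=-\ka pw'-\beta Qw'$. Since $w'=p-p''$, we have $pw'=p^2+p'^2-(pp')'$. This proves \eqref{flux}. The bound follows from Lemma \ref{lemm:body}.
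\end{proof}

\begin{lemm}\label{lemm:mean}
If $w$ is admissible, there is a constant $C$, depending on $w$, such that for all $a\in\Rr$ and $\ell\ge1$,
\[
\Big|\frac1\ell\int_a^{a+\ell}(w^2-2r)\,d\xi\Big|\le\frac C{\sqrt\ell}.
\]
\end{lemm}

\begin{proof}
The integrand is $\IM\cF$. Apply Cauchy's theorem to $\cF$ on the rectangle $[a,a+\ell]\times[-\sqrt\ell,0]$. Each of the other three sides contributes $O(\sqrt\ell)$.
\end{proof}

\begin{lemm}\label{lemm:drag}
For every steady flow, $r(-\infty)=0$ and $R=r(+\infty)=-\int_\Rr\beta Qw'\,d\xi$.
\end{lemm}

\begin{proof}
The translates $w(\cdot+a)$ tend to $0$ locally as $a\to-\infty$. Thus $r(-\infty)=0$, and \eqref{flux} gives $r(+\infty)=-\int\beta Qw'$.

The hydrostatic part of $\Pi$ exerts no horizontal force. So Blasius' formula, with counterclockwise integration, reads
\[
R=\RE\Big(\frac i2\oint_{\p K}\frac{f'^2}{z'}\,d\zeta\Big)=\RE\Big(\frac i2\oint_{\p K}\frac{f'^2-1}{z'}\,d\zeta\Big).
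\]
The second equality holds because $1/z'$ is holomorphic in $\Cc_-$. By reflection $f-\zeta$ is holomorphic at infinity, so the last integrand is $O(|\zeta|^{-2})$. Deforming the contour onto the real axis yields
\[
R=\mez\IM\int_\Rr\frac{(1+b)^2-1}{z'}\,d\xi=-\mez\int_\Rr\big((1+b)^2-1\big)\frac{w'}{|z'|^2}\,d\xi=-\int_\Rr\beta Qw'\,d\xi.\qedhere
\]
\end{proof}

\subsection{The resistance controls a free wave}
The expression \eqref{Rfree} has no evident sign. Nevertheless it is coercive, with no assumption of smallness, periodicity or decay.

\begin{prop}\label{prop:coercive}
Every free wave has $R\ge0$ and
\begin{equation}\label{coercive}
P_h(w^2)(\xi)\le4R\qquad\text{for all }\xi\in\Rr\text{ and }h\ge2+2\sqrt R .
\end{equation}
In particular, the only free wave with $R\le0$ is $w=0$.
\end{prop}

\begin{proof}
The function $\IM\cF$ is bounded and harmonic, with boundary values $w^2-2R$. Therefore
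\begin{equation}\label{poisson}
P_s(w^2)(\xi)=2R+\IM\cF(\xi-is)\qquad\text{for all }s>0.
\end{equation}
Fix $\xi$ and let $M(h)=\sup_{s\ge h}P_s(w^2)(\xi)$. This function is bounded, continuous and nonincreasing. So there is exactly one $h_1\ge2$ with $h_1=2+\sqrt{M(h_1)}$. Write $M=M(h_1)$.

By \eqref{Wbound} and the Cauchy--Schwarz inequality, $|W'(\xi-it)|\le\sqrt M/t$ for $t\ge h_1$. Hence for $s\ge h_1$,
\[
|\cF(\xi-is)|\le\int_{h_1}^\infty\frac{M\,dt}{t(t-\sqrt M)}\le\frac M{h_1-\sqrt M}=\frac M2 .
\]
Taking the supremum over $s\ge h_1$ in \eqref{poisson}, we get $M\le2R+M/2$, that is, $M\le4R$. Thus $R\ge0$ and $h_1\le2+2\sqrt R$, and \eqref{coercive} follows.
\end{proof}

\begin{coro}\label{coro:Rstar}
We have $R_*\ge1/750$.
\end{coro}

\begin{proof}
Otherwise there are free waves $w_n$ with $R\le1/750$ such that, after translation, $Q_n=1-2w_n$ satisfies $Q_n(0)\to0$. Since $|w_n'|\le|z_n'|=Q_n^{-1/2}$, we have $|(Q_n^{3/2})'|\le3$. So $\liminf w_n(\xi)\ge\mez\big(1-(3|\xi|)^{2/3}\big)$, and
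\[
\liminf_{n\to\infty}\int_{-1/3}^{1/3}w_n^2\,d\xi\ge\frac16\int_0^1(1-t^{2/3})^2\,dt=\frac4{105}.
\]
The value $h=2.1$ is allowed in \eqref{coercive}. It gives
\[
\frac4{750}\ge\frac4{105}\cdot\frac h{\pi(h^2+1/9)}>0.0056,
\]
which is false.
\end{proof}

\section{A priori bounds}\label{sec:bounds}

\subsection{Regularity and compactness}

\begin{lemm}\label{lemm:reg}
Let $(d,w)$ solve $(E_\ka)$ with $0\le\ka\le1$. Suppose that $|w|+|\log Q|\le A$ and $\|\log(1+b)\|_{C_b^k}\le A_k$ for all $k$. Then $w\in C_b^\infty$, and its norms are bounded in terms of $A$ and the $A_k$ alone.
\end{lemm}

\begin{proof}
On $\Rr$ we have
\[
\tau=\log(1+b)-\mez\log Q,\qquad w'=e^\tau\sin\theta .
\]
So $\tau$ and $w'$ are bounded, and $w$ is bounded in $C_b^{0,1/2}$. Suppose that $w$ is bounded in $C_b^{k,1/2}$. Then so are $p$, $Q$ and $\tau$. The function $\tau+i\theta$ is bounded and holomorphic in $\Cc_-$, with $|\theta|<\pi/2$. The local H\"older estimate for conjugate harmonic functions therefore bounds $\theta$ in $C_b^{k,1/2}$. Hence $w$ is bounded in $C_b^{k+1,1/2}$, and the lemma follows by induction.
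\end{proof}

\begin{lemm}\label{lemm:compact}
Let $0<\delta<1$. The solutions of $(E_\ka)$ with $0\le\ka\le\delta^2/4$ and $\mm\ge\delta$ are bounded in every $C_b^k$ by constants that depend only on $k$ and $\delta$. Let $(d_n,w_n)$ be such solutions, with frictions $\ka_n\to\ka$.
\begin{itemize}
\item[(i)] Along a subsequence, $d_n\to d\in(-\infty,\infty]$ and $w_n\to w$ locally, where $(d,w)$ solves $(E_\ka)$ and has margin at least $\delta$.
\item[(ii)] If $|\xi_n|\to\infty$, then along a subsequence $w_n(\cdot+\xi_n)\to\wt w$ locally, where $(\infty,\wt w)$ solves $(E_\ka)$ and has margin at least $\delta$.
\end{itemize}
\end{lemm}

\begin{proof}
The bounds follow from \eqref{Qlower} and Lemmas \ref{lemm:body} and \ref{lemm:reg}. The Arzel\`a--Ascoli theorem then provides the subsequences. Local convergence passes to $z'$ and $p$. In case (i) it passes to $\eta$ as well, and hence to $\dist(B_d,S)$ if $d<\infty$. Thus the lower bound on the margin persists. The coefficient $b$ converges by Lemma \ref{lemm:body}(iii) in case (i), and it tends to zero by Lemma \ref{lemm:body}(ii) in case (ii).
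\end{proof}

\subsection{Bounds in the absence of friction}
The next proposition shows that the margin of a true solution can become small in only three ways. Its last step adapts the pressure argument of Spielvogel \cite{Spielvogel} and Toland \cite{Toland}.

\begin{prop}\label{prop:apriori}
Let $(d,w)$ solve $(E_0)$, with $\dist(B_d,S)\ge\delta$.
\begin{itemize}
\item[(i)] We have $\sup|w|\le C(\delta)$. For free waves the bound is an absolute constant.
\item[(ii)] Suppose also that $1-2w\ge\delta$ and that one of the following holds:
\[
\cos\theta\ge\delta\text{ on }\Rr,\qquad\text{or}\qquad\Pi\ge0\text{ on }\p B_d,\qquad\text{or}\qquad d=\infty .
\]
Then $\mm(d,w)\ge\delta_1$, where $\delta_1>0$ depends only on $\delta$.
\end{itemize}
\end{prop}

\begin{proof}
(i) We know that $w<\mez$. Put $M=\sup(-w)$ and $L=M^{3/2}/(4\Lambda)$. We shall bound $M$ in terms of $\Lambda$ alone, which suffices by Lemma \ref{lemm:body}(i). We may assume that $M\ge1$ and $L\ge4M$.

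Choose $\xi_0$ with $w(\xi_0)\le-3M/4$. Wherever $w\le-M/2$, the equation gives $|w'|\le|z'|\le\Lambda M^{-1/2}$. Hence both of these inequalities hold for $|\xi-\xi_0|\le L$.

Since $|\theta|<\pi/2$, the bounded harmonic function $\varphi=\RE\sqrt{z'}$ satisfies $|z'|/2\le\varphi^2\le|z'|$. For $|t|\ge L$, the Poisson kernel of height $h$ is at most $2h/L$ times the one of height $L$. Also $|z'(\xi_0-iL)|\le1+M/L\le2$ by \eqref{Wbound}. So for $0<h\le4M$,
\[
\varphi(\xi_0-ih)\le\Lambda^{1/2}M^{-1/4}+\frac{2h}L\,\varphi(\xi_0-iL)\le C(\Lambda)M^{-1/4}.
\]
Thus $|z'|\le C(\Lambda)M^{-1/2}$ on this vertical segment, and
\[
-M-C(\Lambda)M^{1/2}\le\IM z(\xi_0-4iM)\le-4M+\mez .
\]
This bounds $M$.

(ii) By part (i), Lemma \ref{lemm:body}(i) and the equation, $|\tau|\le C(\delta)$ on $\Rr$ and hence in $\Cc_-$. Therefore only a lower bound on $\cos\theta$ is missing, and the first case is proved.

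In the other two cases $\Pi\ge0$ throughout the fluid. Indeed, $\Pi$ is superharmonic, bounded below, and nonnegative on the boundary.

Since $z'$ is bounded, $K$ lies at a distance at least $2h_0$ from $\Rr$, where $h_0=h_0(\delta)>0$. By odd reflection and Lemma \ref{lemm:body}(i), $f'$ is bounded with all its derivatives in the strip $|\sigma|\le h_0$. Lemma \ref{lemm:reg} now bounds $w$ in every $C_b^k$. All these bounds depend only on $\delta$.

Suppose that $\cos\theta_n(\xi_n)\to0$ for a sequence of such solutions. Translate $\xi_n$ to the origin and pass to a subsequence along which $z_n'$, $f_n'$ and $\IM z_n$ converge smoothly on bounded parts of the strip $-h_0\le\sigma\le0$. In the limit, with $U=f'/z'$, the function
\[
\Pi=\mez-\IM z-\mez|U|^2
\]
is nonnegative, vanishes on $\Rr$, and satisfies $\Delta\Pi=-2|U'|^2\le0$. It is not identically zero, because otherwise $U$ and then $\IM z$ would be constant. Hopf's lemma gives $\Pi_\sigma<0$ on $\Rr$.

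On the other hand, $\arg U=-\theta$ on $\Rr$. So the Cauchy--Riemann equations give
\[
\Pi_\sigma=-|z'|\cos\theta-|U|^2\theta_\xi\qquad\text{on }\Rr .
\]
At the origin $\cos\theta=0$, and $\theta_\xi=0$ there because $|\theta|\le\pi/2$ everywhere. This is a contradiction.
\end{proof}

\section{The problem with friction}\label{sec:friction}

Throughout this section we fix $0<\delta<1$ and $0<\ka\le\delta^2/4$. Let $X_a^j$ be the space with norm $\sum_{l\le j}\|\langle\xi\rangle^af^{(l)}\|_{L^2}$, where $\langle\xi\rangle=(1+\xi^2)^{1/2}$. We take
\[
a=1/8,\qquad X=X_a^2\subset C_b^{1,1/2}.
\]

\begin{prop}\label{prop:friction}
There is a compact connected set $\cC_\ka\subset(-\infty,\infty]\times X$ of solutions of $(E_\ka)$ with $\mm\ge\delta$. It contains $(\infty,0)$ and a point at which $\mm=\delta$.
\end{prop}

\subsection{A compact fixed point equation}
Let $\cH$ be the Fourier multiplier $i\sign(k)$. For real $T\in L^2$, the function $T+i\cH T$ belongs to the Hardy space of $\Cc_-$. Let $A_\ka w=|D|w-w-\ka p$. Its symbol is
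\[
\alpha(k)=|k|-1-\frac{i\ka k}{1+k^2},
\]
which has no real zeros because $\ka>0$. So $1/\alpha$ and $k/\alpha$ are bounded Lipschitz functions. The Fourier transform maps $X_a^0$ onto $H^a$. Multiplication by $\sign(k)$ or by a bounded Lipschitz function is bounded on $H^s(\Rr)$ for $0\le s<\mez$. Hence
\begin{equation}\label{multipliers}
\cH:X_s^j\to X_s^j\quad\text{and}\quad A_\ka^{-1}:X_s^j\to X_s^{j+1}\quad\text{are bounded for }s\in\{a,2a\}.
\end{equation}

The margin is continuous on the open subset of $(-\infty,\infty]\times X$ where $w$ is admissible. Thus $\{\mm>\delta\}$ is open and $\{\mm\ge\delta\}$ is closed. For $(d,w)$ in the latter set, \eqref{Qlower} allows us to define
\[
v=w+\ka p,\qquad T=\log(1+b)-\mez\log(1-2v),\qquad\omega=T+i\cH T,
\]
and
\begin{equation}\label{defN}
N=\RE(e^\omega-1-\omega)-\mez\big(\log(1-2v)+2v\big)+\log(1+b),\qquad\cT(d,w)=A_\ka^{-1}N .
\end{equation}

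\begin{lemm}\label{lemm:fixed}
The map $\cT:\{\mm\ge\delta\}\to X$ is continuous, and it is compact on subsets where $\|w\|_X$ is bounded. Its fixed points are exactly the solutions of $(E_\ka)$ in $\{\mm\ge\delta\}$. At every fixed point, $\omega=\log z'$.
\end{lemm}

\begin{proof}
By Lemma \ref{lemm:body}, $\log(1+b)$ is bounded in $X_{2a}^2$ and depends continuously on $(d,w)$ in that space, including at $d=\infty$. So $v$, $T$ and $\omega$ are bounded and continuous in $X_a^2$. The first two terms of $N$ are smooth functions of $\omega$ and $v$ that vanish to second order at $0$. Since $X_a^2\cdot X_a^2\subset X_{2a}^2$, the function $N$ is bounded in $X_{2a}^2$ and continuous in $X_a^2$. By \eqref{multipliers}, $\cT$ is bounded in $X_{2a}^3$, and this space embeds compactly in $X$.

The equation $A_\ka w=N$ is the same as $|D|w=\RE(e^\omega-1)$. Both $W'$ and $e^\omega-1$ belong to the Hardy space. So this equation holds if and only if $z'=e^\omega$, which implies $(E_\ka)$. Conversely, if $(E_\ka)$ holds, then $\log z'$ belongs to the Hardy space and has real part $T$. Hence $\log z'=\omega$.
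\end{proof}

\subsection{Bounds for the fixed points}
Let $Z$ be the set of fixed points of $\cT$ in $\{\mm\ge\delta\}$.

\begin{lemm}\label{lemm:Z}
The set $Z$ is compact, and its only element with $d=\infty$ is $(\infty,0)$. For $(d,w)\in Z$ the function $\rho=r-\ka pp'$ satisfies
\begin{equation}\label{monotone}
\rho(\xi_2)\le\rho(\xi_1)+C\int_{\xi_1}^{\xi_2}\frac{dt}{1+t^2}\qquad\text{for }-\infty\le\xi_1<\xi_2,\qquad\rho(-\infty)=0,
\end{equation}
where $C$ depends on $\delta$ but not on $\ka$.
\end{lemm}

\begin{proof}
By Lemma \ref{lemm:compact}, $Z$ is bounded in every $C_b^k$. Each $w\in X$ vanishes at infinity. So the translates of a fixed point tend to $0$ locally, and $\rho(\pm\infty)=0$. Lemma \ref{lemm:flux} now gives \eqref{monotone} as well as
\begin{equation}\label{dissipation}
\ka\int_\Rr(p^2+p'^2)\,d\xi=-\int_\Rr\beta Qw'\,d\xi\le C .
\end{equation}
If $d=\infty$, then $\beta=0$. So $p=0$, whence $w'=p-p''=0$ and $w=0$.

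Next we claim that
\[
\varepsilon(L):=\sup_Z\ \sup_{|\xi|\ge L}\big(|\omega|+|v|\big)\to0\qquad\text{as }L\to\infty .
\]
Let $(d_n,w_n)\in Z$ and $|\xi_n|\to\infty$. It is enough to show that any limit $\wt w$ given by Lemma \ref{lemm:compact}(ii) is zero. This limit solves $(E_\ka)$ with $b=0$, and $\int(\wt p^{\,2}+\wt p'^2)<\infty$ by \eqref{dissipation}. Therefore any local limit of $\wt w(\cdot+t_n)$ with $|t_n|\to\infty$ has $p=0$ and is constant. For a constant we have $z'=1$, so the equation forces the constant to be $0$. It follows that $\wt\rho(\pm\infty)=0$. Then \eqref{flux} gives $\wt p=0$, and so $\wt w=0$ by the same reasoning. This proves the claim.

From \eqref{defN} we have the pointwise bound
\[
|N|+|N'|\le C\big(|\omega|+|v|\big)\big(|\omega|+|\omega'|+|v|+|v'|\big)+C\big(|b|+|b'|\big).
\]
Since $\omega=\log(1+|D|w+iw')$, the norms of $\omega$ and $v$ in $X_a^1$ are at most $C\|w\|_X$. On $[-L,L]$ we use the uniform $C_b^k$ bounds. Together with \eqref{multipliers}, this yields
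\[
\|w\|_X\le C\|N\|_{X_a^1}\le C\varepsilon(L)\|w\|_X+C(L),
\]
where the constants depend on $\ka$ and $\delta$ but not on the element of $Z$. Taking $L$ large shows that $Z$ is bounded in $X$. Lemma \ref{lemm:fixed} then shows that it is compact.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:friction}]
We use $\lambda=e^{-d}\in[0,\infty)$ as the parameter. Let $\cC_\ka$ be the component of $Z$ that contains $(\infty,0)$, and suppose that it does not meet $\{\mm=\delta\}$. By the separation lemma for compact metric spaces \cite[Chapter I]{Whyburn}, $Z$ is a disjoint union of compact sets $Z_1\supset\cC_\ka$ and $Z_2\supset Z\cap\{\mm=\delta\}$. So $Z_1$ has a bounded, relatively open neighborhood $\mathcal V\subset[0,\infty)\times X$ whose closure lies in $\{\mm>\delta\}$ and misses $Z_2$.

There are no fixed points on the relative boundary of $\mathcal V$. Hence the Leray--Schauder degree \cite{LerSch} of $I-\cT$ on the slices of $\mathcal V$ is independent of $\lambda$. At $\lambda=0$ the only fixed point is $w=0$, and $\cT(\infty,w)=O(\|w\|_X^2)$. So the degree is $1$. But the slices are empty for $\lambda\ge e^{1/2}$, since $d>-\mez$. This is a contradiction.
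\end{proof}

\section{Proof of the global existence}\label{sec:proof}

\subsection{Vanishing friction}
Theorem \ref{main} will follow from a more quantitative statement.

\begin{theo}\label{theo:finite}
Let $\delta>0$ and $0<R_1<R_*$. There is a compact connected set $\cC(\delta,R_1)$ of steady flows that contains the uniform stream and a flow for which at least one of the inequalities
\begin{equation}\label{four}
\inf(1-2w)<\delta,\qquad\dist(B_d,S)<\delta,\qquad\inf\cos\theta<\delta,\qquad R>R_1
\end{equation}
holds. On this set the profiles are bounded in every $C_b^k$, the radiation condition holds uniformly, and $R$ is continuous.
\end{theo}

\begin{proof}
By \eqref{Rstar}, the free waves with $R\le R_1$ have a common positive lower bound for $1-2w$. So Proposition \ref{prop:apriori}(ii) provides $\delta_1\in(0,1]$ with the following two properties.
\begin{itemize}
\item[(A)] Every free wave with $R\le R_1$ has margin at least $\delta_1$.
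\item[(B)] Every steady flow with margin less than $\delta_1$ satisfies one of the first three inequalities in \eqref{four}.
\end{itemize}
Put $\delta_2=\delta_1/2$. Choose $\ka_n\downarrow0$ with $\ka_n\le\delta_2^2/4$, and let $\cC_{\ka_n}$ be given by Proposition \ref{prop:friction} with margin $\delta_2$.

{\it Step 1: the limit set.} By Lemma \ref{lemm:compact}, all the $\cC_{\ka_n}$ lie in one compact metric space. It consists of the pairs $(d,w)$ with $d\in[-\mez,\infty]$ and with fixed bounds on $w$ in every $C_b^k$, and it carries the topology of local convergence. The sets $\cC_{\ka_n}$ are connected in this space and share the point $(\infty,0)$. Let $\cC(\delta,R_1)$ consist of the limits of all convergent subsequences of points $(d_n,w_n)\in\cC_{\ka_n}$. This set is compact and connected \cite[Chapter I]{Whyburn}. By Lemma \ref{lemm:compact}(i), its elements solve $(E_0)$ and have margin at least $\delta_2$.

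{\it Step 2: the radiation condition.} Since $\ka_np_np_n'\to0$ uniformly, \eqref{monotone} passes to the limit. It gives
\[
r(\xi)\le C/|\xi|\qquad\text{for all }\xi<0\text{ and all }(d,w)\in\cC(\delta,R_1).
\]
Take any sequence $(d_j,w_j)$ in $\cC(\delta,R_1)$ and any $\xi_j\to-\infty$. By Lemma \ref{lemm:compact}(ii), a subsequence of $w_j(\cdot+\xi_j)$ converges locally to a free wave. Its resistance is $\lim r_j(\xi_j)\le0$, so it is zero by Proposition \ref{prop:coercive}. Therefore $w(\xi)\to0$ as $\xi\to-\infty$, uniformly on $\cC(\delta,R_1)$.

Thus the elements of $\cC(\delta,R_1)$ are steady flows. The map $w\mapsto\eta$ is continuous on this set, because $\RE z'\ge\delta_2$. The drag is continuous by Lemmas \ref{lemm:flux} and \ref{lemm:drag} and dominated convergence.

{\it Step 3: the endpoint.} Choose $(d_n,w_n)\in\cC_{\ka_n}$ with margin exactly $\delta_2$. We may assume that this sequence converges to a flow $(d,w)\in\cC(\delta,R_1)$. We show that $(d,w)$ satisfies one of the inequalities \eqref{four}.

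Suppose first that $\dist(B_{d_n},S_n)=\delta_2$ for infinitely many $n$. Then $d$ is finite and $\dist(B_d,S)=\delta_2<\delta_1$, so (B) applies. Otherwise there are points $\xi_n$ with $\mm_{\xi_n}(w_n)\to\delta_2$. If a subsequence of $\xi_n$ is bounded, then $\mm(d,w)\le\delta_2$ and (B) applies again.

It remains to consider $|\xi_n|\to\infty$. Along a subsequence, $w_n(\cdot+\xi_n)$ converges locally to a free wave $\wt w$ with $\mm_0(\wt w)=\delta_2<\delta_1$. By (A), its resistance satisfies
\[
\wt R=\lim_{n\to\infty}\rho_n(\xi_n)>R_1>0 .
\]
By \eqref{monotone}, no subsequence of $\xi_n$ can tend to $-\infty$. So $\xi_n\to+\infty$. For any fixed $\xi>0$ and all large $n$, \eqref{monotone} gives $\rho_n(\xi_n)\le\rho_n(\xi)+C/\xi$. Letting $n\to\infty$ and then $\xi\to\infty$, and using Lemma \ref{lemm:drag}, we obtain
\[
R_1<\wt R\le r(+\infty)=R .
\]
This is the last inequality in \eqref{four}.
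\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
The lower bound on $R_*$ is Corollary \ref{coro:Rstar}. Take $0<R_j\uparrow R_*$ and put $\cC=\bigcup_j\cC(1/j,R_j)$. All these sets contain the uniform stream, so $\cC$ is connected. One of the four inequalities \eqref{four} occurs for infinitely many $j$.

The first inequality gives (a), since $|\nabla\Psi|^2=1-2w$ on $S$. The second gives (b). The fourth gives (d), because $R$ is continuous on each $\cC(1/j,R_j)$ and vanishes for the uniform stream. The third shows that the slope is unbounded on $\cC$. If in that case (a) and (b) both fail, then by Proposition \ref{prop:apriori}(ii) the flows in $\cC$ with $\Pi\ge0$ on $\p B_d$ have uniformly bounded slopes. So (c) holds.

Finally, a steady flow with $d=\infty$ is a free wave with $r=r(-\infty)=0$. By Proposition \ref{prop:coercive} it is the uniform stream. Since $\cC$ contains other flows and is connected, its depths fill an interval $(d_0,\infty]$ at least.
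\end{proof}

\begin{proof}[Proof of Theorem \ref{wake}]
By Lemma \ref{lemm:drag}, $r(\xi)\to R$ as $\xi\to+\infty$. Lemma \ref{lemm:mean} then gives
\begin{equation}\label{windows}
\limsup_{a\to+\infty}\Big|\frac1\ell\int_a^{a+\ell}w^2\,d\xi-2R\Big|\le\frac C{\sqrt\ell}\qquad\text{for all }\ell\ge1 .
\end{equation}
Since $d\Phi=(1+b)\,d\xi$ and $b$ is integrable, the formula in \eqref{dragformula} follows. In particular $R\ge0$.

If $R>0$, fix $\ell$ with $C/\sqrt\ell<R$. By \eqref{windows}, every $\xi$-interval of length $\ell$ far enough downstream contains a point where $w^2\ge R$. Since $\xi\mapsto\RE z(\xi)$ is bi-Lipschitz, the same is true of $\eta$ with some other length $L$.

By Lemma \ref{lemm:compact}(ii), every sequence $w(\cdot+\xi_n)$ with $\xi_n\to+\infty$ has a subsequence that converges locally to a free wave $\wt w$ of resistance $R$. Lemma \ref{lemm:mean} and Proposition \ref{prop:apriori}(i) give $R\le\mez\sup\wt w^2\le C_0$. If $R=0$, then every such $\wt w$ vanishes by Proposition \ref{prop:coercive}. Hence $w(\xi)\to0$ as $\xi\to+\infty$.
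\end{proof}

\appendix

\section{Riemann mapping and proof of Proposition \ref{prop:riemann}}\label{app:riemann}

Let $w$ be admissible and put $c_0=\inf\RE z'$. Integrating $z'$ along segments gives
\[
c_0|\zeta_1-\zeta_2|\le|z(\zeta_1)-z(\zeta_2)|\le\sup|z'|\,|\zeta_1-\zeta_2| .
\]
The function $\xi\mapsto\RE z(\xi)$ is an increasing bi-Lipschitz bijection of $\Rr$. So $z(\Rr)$ is the graph of a bounded Lipschitz function $\eta$, and $\eta\in C_b^\infty$ if $w\in C_b^\infty$. The image $z(\Cc_-)$ is open, and it is relatively closed in the complement of this graph. Hence it is one of the two components of that complement. Since $\IM z-\sigma$ is bounded, it is the lower one.

Conversely, let $\eta\in C_b^\infty$. Let $\Psi_0$ be the harmonic function in $\Omega$ such that $\Psi_0=0$ on $S$ and $\Psi_0-y$ is bounded. It is negative in $\Omega$. By Schauder estimates its derivatives of all positive orders are bounded. The boundary satisfies a uniform interior ball condition, so Harnack's inequality and Hopf's lemma give $\p_y\Psi_0\ge c_1>0$ on $S$. The maximum principle extends this bound to $\Omega$.

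Let $Z=\Phi_0+i\Psi_0$ be holomorphic. Each level set of $\Psi_0$ is a graph over the whole $x$-axis, and along it
\[
\frac{d\Phi_0}{dx}=\frac{|\nabla\Psi_0|^2}{\p_y\Psi_0}\ge c_1 .
\]
So $Z$ is a bijection of $\overline\Omega$ onto $\overline{\Cc_-}$. Its inverse $z$ has bounded derivatives of all positive orders, and $\RE z'=\RE Z'/|Z'|^2$ is bounded below by a positive number. There is exactly one choice of the additive constant in $\Phi_0$ for which $\RE z(-i)=0$. The harmonic function $\IM z-\sigma$ is bounded, so it is the Poisson integral of $w=\IM z|_\Rr$. Hence $z$ is given by \eqref{defz}. Uniqueness of $w$ follows from the uniqueness of $\Psi_0$.

\section{Proof of Lemma \ref{lemm:body}}\label{app:body}

{\it Existence and uniqueness.} For $\gamma\in\Rr$, let $u$ be the bounded harmonic function in $\Cc_-\setminus K$ with $u=0$ on $\Rr$ and $u=\gamma-\sigma$ on $\p K$. Let $u_0$ be the one with boundary values $0$ on $\Rr$ and $1$ on $\p K$. By odd reflection, both are $O(|\zeta|^{-1})$ and their gradients are $O(|\zeta|^{-2})$. Green's identity gives
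\[
\oint_{\p K}\p_n(\sigma+u)\,ds=\oint_{\p K}\p_nu\,ds=\oint_{\p K}(\gamma-\sigma)\,\p_nu_0\,ds .
\]
By Hopf's lemma $\p_nu_0$ has a strict sign. So $\psi=\sigma+u$ solves \eqref{psi} for exactly one $\gamma$, and this $\gamma$ is a weighted average of $\sigma$ over $\p K$. In particular,
\begin{equation}\label{gamma}
\min_K|\sigma|\le-\gamma\le\max_K|\sigma|,\qquad|u|\le\diam K .
\end{equation}

{\it Proof of} (i). By \eqref{gamma}, the harmonic functions $-\psi-\Lambda^{-1}|\sigma|$ and $\Lambda|\sigma|+\psi$ are nonnegative on $\Rr\cup\p K$. They are also bounded below. So they are nonnegative everywhere, and the bounds on $1+b=\psi_\sigma$ follow.

If $\dist(B_d,S)\ge\delta$, then $-\IM z^{-1}$ is positive and harmonic on the open $\delta$-neighborhood of $B_d$. Harnack's inequality bounds $\Lambda$ in terms of $B$ and $\delta$.

{\it Proof of} (ii). Here the constants depend on $\delta$. The map $z$ is bi-Lipschitz with constant $1/\delta$. Therefore $\diam K\le C$ and $\dist(K,\Rr)\ge\delta^2$. Let $\zeta_0=z^{-1}(-id)\in K$. Since $z(-i)$ and $\IM z-\sigma$ are bounded and $d>-\mez$, we have $|\zeta_0|\le C(1+|d|)$ and $|\IM\zeta_0|\ge(1+|d|)/C$. Hence
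\begin{equation}\label{zeta0}
|\xi-\zeta_0|^2\ge(1+\xi^2+d^2)/C\qquad\text{for all }\xi\in\Rr .
\end{equation}

Let $K^*$ be the mirror image of $K$ in the real axis. Reflection extends $F=f'-1=u_\sigma+iu_\xi$ holomorphically to $\Cc\setminus(K\cup K^*)$, and $F(\infty)=0$. Choose a smooth cutoff $\chi$ that equals $1$ on the $\delta^2/4$-neighborhood of $K$, is supported in the $\delta^2/2$-neighborhood, and has $|\nabla\chi|\le C$. Let $\chi^*$ be its mirror image. The Cauchy--Pompeiu formula for $(1-\chi-\chi^*)F$ gives
\[
b(\xi)=-\frac1\pi\int_{\Cc}\frac{F\,(\bar\p\chi+\bar\p\chi^*)(t)}{\xi-t}\,dA(t).
\]
By \eqref{gamma} and the interior gradient estimate, $|F|\le C$ on the supports of $\nabla\chi$ and $\nabla\chi^*$. Both $F\bar\p\chi$ and $F\bar\p\chi^*$ have integral zero, because $F$ has the single-valued primitive $f-\zeta$. So we may subtract $1/(\xi-\zeta_0)$ from the kernel in the first term and $1/(\xi-\bar\zeta_0)$ in the second. This yields $|b^{(k)}(\xi)|\le C_k|\xi-\zeta_0|^{-2-k}$. Together with \eqref{zeta0}, it proves (ii).

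{\it Proof of} (iii). If $d=\infty$, the assertion follows from (ii). If $d<\infty$, then $z_n\to z$ locally uniformly in $\Cc_-$. So $z_n^{-1}\to z^{-1}$ with all derivatives near $B_d$, and the curves $\p K_n$ converge smoothly to $\p K$. The numbers $\gamma_n$ and the functions $u_n$ are bounded by \eqref{gamma}. By Schauder estimates, every subsequence of $\psi_n$ has a further subsequence that converges smoothly, on bounded sets and up to the boundary, to a solution of \eqref{psi}. This solution is $\psi$ by uniqueness. In view of the bounds (ii), $b_n\to b$ locally.

\end{document}
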